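# Integrable geodesics at a few energies and angular momenta single out the Kerr–Newman space-time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Models of stellar orbits and black hole images rely on the Carter constant to solve geodesic motion. We determine which isolated, stationary, axially symmetric Einstein–Maxwell fields of nonzero mass have such a constant, allowing any degree in the momenta. The only ones are Kerr–Newman. The constant need not exist for all geodesics: four choices of energy and angular momentum suffice. In vacuum two choices force Kerr, and for a static vacuum field one choice forces Schwarzschild. No horizon or equatorial symmetry is assumed.

## I. Introduction

Stellar orbits at the galactic centre and images of black holes [1] are interpreted through the geodesics of stationary axisymmetric metrics. In the Kerr and Kerr–Newman space-times these geodesics reduce to quadratures. Besides the energy $E$, the angular momentum $L$ and the rest mass $\mu$, they conserve Carter's constant, which comes from a Killing tensor [2].

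Ospino, Hernández-Pastora and Núñez [3] claimed such a tensor for every stationary axisymmetric metric. However, their passage from a Hamilton–Jacobi function $f(r,\theta)$ to the equations they integrate uses $f_{,r\theta}=0$, which is the separability in question.

Other work points the opposite way. Brink [4] searched for vacuum metrics with Killing tensors of rank two and four. Markakis [5] treated the Newtonian problem in those degrees and conjectured that only the Kerr class is integrable; see also [6]. Kruglikov and Matveev [7] and Vollmer [8] excluded Killing tensors up to rank eleven for particular metrics, and Vollmer reduced rank three in Weyl's class. Maciejewski, Przybylska and Stachowiak [9] excluded meromorphic integrals for one Zipoy–Voorhees metric. Recently Kokkinos [10] settled rank two for static vacuum fields and, under an alignment condition, for static electrovacuum fields. Each of these results fixes either the rank or the metric.

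We fix neither, and we also allow rotation, a Maxwell field, and integrals that exist only at isolated values of $E$ and $L$, in the sense of [11].

Call a level $(E,L,\mu)$, with $E\ne0$, *integrable* if, on some open set of the far region, a polynomial in the meridional momenta with smooth coefficients is conserved on that level and is not constant on it. Complex momenta are allowed, so bound energies are included. Let $M$ be the mass and $e$ the complex (electric and magnetic) charge. Call $\beta=\mu^2/E^2$ *admissible* if
$$\beta\ne1,2,\qquad (15-3\beta)M^2\ne(3-\beta)|e|^2 .$$
At most three values are excluded. Light rays have $\beta=0$. Isolated fields are defined in Sec. II.

**Theorem 1.** *An isolated vacuum field with $M\ne0$ is Kerr if it is integrable on two levels with the same admissible $\beta$ and different $L/E$. If the field is static, one admissible level suffices, and the field is Schwarzschild.*

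**Theorem 2.** *Let an isolated Einstein–Maxwell field with $M\ne0$ be integrable on three levels with distinct admissible $\beta$, and on a fourth that shares one of these $\beta$ but has a different $L/E$. Then it is Kerr–Newman.*

**Corollary.** *An isolated Einstein–Maxwell field with $M\neq0$ has a Killing tensor of some rank, invariant under $\partial_t,\partial_\phi$ and not generated by them and the metric, if and only if it is Kerr–Newman.*

The proof continues the integral to complex null infinity, where it constrains data that determine the whole field. Such null data were introduced by Friedrich and extended to the stationary case by Aceña [12]. The holomorphic leading coefficient of an integral goes back to Birkhoff and Kolokol'tsov [13], and the use of complex monodromy as an obstruction to Ziglin [14].

## II. The metric and its null data

### A. Field equations

We write
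$$ds^2=-f(dt-\omega\,d\phi)^2+f^{-1}\big[\mathrm e^{2\gamma}(d\rho^2+dz^2)+\rho^2d\phi^2\big],$$
with Ernst potentials $\mathcal E=(1-\xi)/(1+\xi)$ and $\Phi=q/(1+\xi)$ [15]. Let $R^2=\rho^2+z^2$. The field is *isolated* if $\gamma\to0$ at infinity and $R\xi$, $Rq$ are analytic there in $z/R^2$ and $\rho^2/R^4$, with limits $M\in\mathbb R$ and $e$. This is the usual setting of multipole theory [16].

Put $\zeta=z+i\rho$ and $\eta=z-i\rho$, and treat them as independent. A star denotes the analytically continued complex conjugate. Let
$$\Xi=(\xi,q),\qquad \langle\Xi^*,\Xi\rangle=\xi^*\xi-q^*q,\qquad \Delta=1-\langle\Xi^*,\Xi\rangle ,$$
and $\Omega=-2i\omega$. Then $f^{-1}=(1+\xi)(1+\xi^*)/\Delta$. For a suitable orientation of $\phi$, the field equations are
$$\Xi_{\zeta\eta}+\frac{\Xi_\zeta-\Xi_\eta}{2(\eta-\zeta)}=-\frac{\langle\Xi^*,\Xi_\zeta\rangle\Xi_\eta+\langle\Xi^*,\Xi_\eta\rangle\Xi_\zeta}{\Delta},\tag{1}$$
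$$\gamma_\zeta=(\zeta-\eta)G_{\zeta\zeta},\quad \gamma_\eta=(\eta-\zeta)G_{\eta\eta},\quad \Omega_\zeta=(\eta-\zeta)\theta_\zeta,\quad \Omega_\eta=(\zeta-\eta)\theta_\eta ,\tag{2}$$
where
$$\Delta^2G=\Delta\langle d\Xi^*,d\Xi\rangle+\langle\Xi^*,d\Xi\rangle\langle d\Xi^*,\Xi\rangle,$$
$$\Delta^2\theta=(1+\xi^*)\big[(1+\xi^*+qq^*)\,d\xi-(1+\xi)q^*dq\big]-\text{c.c.}$$

### B. Expansion at complex null infinity

Let $\eta\to\infty$ at fixed $\zeta$, with $\varepsilon=\eta^{-1/2}$. Then
$$\Xi=\varepsilon Y+\varepsilon^3Y_3+\cdots,\qquad Y=(X,Q),\quad Y_3=(X_3,Q_3).$$
We call $Y$ the *null data*. Put $\sigma=X+X^*$, $\chi=X-X^*$ and $h=XX^*-QQ^*$. Equations (2) give
$$\gamma=\gamma_0(\zeta)-\tfrac14h\varepsilon^2+O(\varepsilon^4),\qquad \Omega=\chi/\varepsilon+\Omega_0(\zeta)+O(\varepsilon).$$

Define $Z=\zeta+O(1/\zeta)$ by $dZ=\mathrm e^{2\gamma_0}d\zeta$. A dot denotes the derivative of a function of one variable, here $Z$. With $[X]=X^*\dot X-X\dot X^*$, Eqs. (2) also give
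$$\ddot\zeta=2\langle\dot Y^*,\dot Y\rangle,\qquad \dot\Omega_0=2[X]-[Q].\tag{3}$$
Each coefficient of $\Xi$ is $Z^{-1/2}$ times a function holomorphic at infinity. Hence $[X]$ and $[Q]$ are $O(Z^{-3})$.

With $\vartheta=\eta\partial_\eta$, Eq. (1) becomes
$$\partial_Z\big[(\vartheta+\tfrac12-\zeta\varepsilon^2\vartheta)\Xi\big]=-\tfrac12\dot\zeta\varepsilon^2\vartheta\Xi-\mathcal N,\tag{4}$$
$$\mathcal N=\frac{1-\zeta\varepsilon^2}{\Delta}\big(\langle\Xi^*,\Xi_Z\rangle\vartheta\Xi+\langle\Xi^*,\vartheta\Xi\rangle\Xi_Z\big).$$
The operator $\vartheta+\frac12$ multiplies $\varepsilon^{2j+1}$ by $-j$. Thus (4) yields each coefficient of $\Xi$ from the earlier ones by a quadrature, whose constant is fixed by decay at infinity. In particular, **the null data determine the field**.

### C. The effective potential

Let $\lambda=1-\beta$ and $b=2iL/E$. After a constant rescaling of the momenta, the level is $p_Zp_\eta=U$, where
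$$U=\frac{\mathrm e^{2(\gamma-\gamma_0)}}{\lambda}\left[\frac1{f^2}-\frac\beta f-\frac{(b+\Omega)^2}{(\eta-\zeta)^2}\right]=1+\sum_{j\ge1}U_j(Z)\,\varepsilon^j .\tag{5}$$
Using $f^{-1}=1+\sigma\varepsilon+(XX^*+h)\varepsilon^2+(X_3+X_3^*+h\sigma)\varepsilon^3+\cdots$, we find
$$\begin{aligned}
\lambda U_1&=(2-\beta)\sigma,\\
\lambda U_2&=\tfrac12\big[(15-3\beta)XX^*-(3-\beta)QQ^*\big],\\
\lambda U_3&=(2-\beta)\big(X_3+X_3^*+\tfrac12h\sigma\big)+2\sigma(XX^*+h)-2\chi(\Omega_0+b),\\
\lambda U_4&=-2b\,\Omega_0-b^2+(\text{terms without }b).
\end{aligned}\tag{6}$$
For admissible $\beta$ we have $U_1\ne0$ and $U_2\sim c/Z$ with $c\ne0$.

## III. Integrals on one level

### A. The leading coefficient

Write $p=p_Z$, so that $p_\eta=U/p$. The even and odd parts of an integral are conserved separately. We may therefore take $F=\sum_{j=0}^Ja_jp^{n-2j}$, and conservation reads
$$\partial_\eta a_{j+1}=-U\partial_Za_j-(n-2j)U_Za_j,\qquad a_{-1}=a_{J+1}=0.\tag{7}$$

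On the real plane $\partial_\eta$ is the Cauchy–Riemann operator, so the $a_j$ are analytic. Integration in $\eta$ continues them to large $|\eta|$ as polynomials in $\log\eta$ whose coefficients are Laurent series in $\varepsilon$.

The formal derivative of a solution of (7) with respect to $\log\eta$ is again a solution. Differentiating as long as the result is nonconstant, we may assume
$$F=F'+K\log\eta ,$$
where $F'$ has no logarithms and $K$ is constant. After subtracting a constant, we may also assume that $a_0\ne0$, and that $a_0$ is nonconstant if $n=0$.

**Lemma 1.** *We have $n>0$, and $a_0=P(Z)$ is a polynomial of degree $n$, which we take monic. The function $U_2$ is a constant multiple of $g=P^{-1/n}$. Moreover $K=0$ unless $n\ge4$.*

*Proof.* By (7), $a_0$ depends only on $Z$, and $a_j=(-\eta)^ja_0^{(j)}/j!+o(\eta^j)$. Since $a_{J+1}=0$, $a_0$ is a polynomial $P$.

The coefficient of $\log\eta$ in $a_1$ is $-(U_2\dot P+n\dot U_2P)$. It equals $K$ if $n=2$ and vanishes otherwise. At infinity,
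$$U_2\dot P+n\dot U_2P=c\,(\deg P-n)Z^{\deg P-2}+O(Z^{\deg P-3}).$$
For $n=2$ this cannot be a nonzero constant. So it vanishes in all cases, and $PU_2^n$ is constant. Finally, $K\neq0$ requires $n$ to be even. ∎

At a root $\alpha$ of $P$ we have $g\sim\text{const}\cdot(Z-\alpha)^{-\nu}$. These *exponents* $\nu$ are positive and add up to $1$.

### B. Variation of constants

Introduce the quantities that would be conserved for $U=1$,
$$k=1/p_\eta,\qquad W=Z-\eta p_\eta^2,$$
and put $s^2=Z-W$. Then $\varepsilon=1/(ks)$ and $p=kU$. Since $a_j=O(\eta^j)$,
$$F'=\sum_{i\ge0}F_i(Z,W)\,k^{n-i},$$
where $s^iF_i$ is a polynomial in $W$ and $F_0=P(W)$.

With $Z$ as time, Hamilton's equations are $dW/dZ=-H_k$ and $dk/dZ=H_W$, where
$$H=k(U-1)=\sum_jU_jk^{1-j}s^{-j}.$$
Setting $\{A,B\}=A_kB_W-A_WB_k$, conservation becomes
$$\partial_ZF'=\{H,F'\}-KU/s^2 .\tag{8}$$
The last term first contributes at $i=n\ge4$. Apart from it,
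$$\partial_ZF_i=-\sum_{j=1}^iU_j\Big[\tfrac j2(n-i+j)s^{-j-2}+(j-1)s^{-j}\partial_W\Big]F_{i-j}.\tag{9}$$

Write $F_i=\sum_lc_l(Z)s^{2l-i}$ and solve (9) for descending $l$. Each $c_l$ follows from the $U_j$ by quadratures, so it continues analytically wherever they do. For odd $i$, $F_i$ is the unique primitive of (9) that is odd in $s$. We always choose this primitive for integrands odd in $s$.

The first two orders are
$$F_1=-nPN,\qquad F_2=\tbinom n2PN^2-nP\,\partial_W\Lambda-\dot P\Lambda+(\text{function of }W),\tag{10}$$
where $P=P(W)$ and
$$N=\tfrac12\int U_1s^{-3}dZ,\qquad \Lambda=\int U_2s^{-2}dZ .$$
We abbreviate $D_j=nP\,\partial_W+j\dot P$. Its kernel is spanned by $g(W)^j$.

### C. The mass potential

Let $\mathcal S_\alpha$ be the span of the functions $(Z-\alpha)^{-1/2-l}$, $l=0,1,2,\dots$

**Lemma 2.** *$\sigma$ lies in the sum of the $\mathcal S_\alpha$ over the roots of $P$.*

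*Proof.* By (10), $sN$ is rational in $W$, with poles only at the roots. Since $\partial_ZN$ is regular there, the principal parts of $N$ are independent of $Z$.

The function $(Z-\alpha)^{-1/2}$, used in place of $U_1$, gives $N=(Z-\alpha)^{1/2}/[(\alpha-W)s]$. Its $\alpha$-derivatives give poles of every order. Subtracting a combination of these functions from $U_1$ leaves a function $\tilde U$ for which $sN$ is polynomial in $W$.

Repeated integration by parts gives $sN=\sum_l\kappa_l\tilde U^{(l)}(Z)s^{2l}$ with all $\kappa_l\ne0$. So $\tilde U$ is a polynomial. It decays at infinity, hence vanishes. ∎

### D. Three energies

**Lemma 3.** *Under the hypotheses of either theorem, $g$ is the same on all the given levels, and*
$$XX^*=M^2g,\qquad QQ^*=|e|^2g.\tag{11}$$

*Proof.* In vacuum this is Lemma 1. Otherwise, let $g_1,g_2,g_3$ belong to the three values of $\beta$. The vectors $(15-3\beta,\,3-\beta)$ are pairwise independent, so the $g_i$ obey a linear relation with nonzero coefficients. If two of them coincide, all do, and (11) follows.

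Suppose they are distinct. Continuation around a loop multiplies each $g_i$ by a constant, and the relation forces these constants to agree. Hence $g_2/g_1$ is a nonconstant rational function, equal to $1$ at infinity.

At one of its zeros $\alpha$, the exponent of $g_1$ is at least $1$, so $g_1=1/(Z-\alpha)$. By the relation, $g_3/g_1$ is finite and nonzero at $\alpha$. Thus $g_3=g_1$, a contradiction. ∎

## IV. Two angular momenta

Take the two levels with equal $\beta$. Replace their integrals by powers with the same degree $n$, and hence the same $P$. Logarithms can then first occur at $i=4$, as a multiple of $Pg^4\log\eta$.

Let $\delta$ denote the difference between the two levels. By (6), $\delta U_1=\delta U_2=0$, and $u=\delta U_3$ is a nonzero constant times $\chi$. By (9), $\delta F_0=\delta F_1=0$, and $\delta F_2$ is a polynomial $P_1(W)$. At the next order,
$$\delta F_3=-(n-2)P_1N-D_2\tau,\qquad \tau=\int us^{-3}dZ.\tag{12}$$

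### A. The gravitational null data

**Lemma 4.** *Every exponent $\nu$ is $\frac12$ or $1$, and $\chi$ lies in the sum of the $\mathcal S_\alpha$ over the roots of $P$.*

*Proof.* By (11), $\chi^2=\sigma^2-4M^2g$, so $\chi$ is algebraic. Fix a generic $Z$. Cut the plane along rays that point away from $Z$ and start at the roots of $P$ and at the singular points of $\chi$. Let $\alpha$ be one of these points and put $w=W-\alpha$.

By Euler's beta integral, a term $(Z-\alpha)^r$ in the Puiseux series of $\chi$ contributes to $\tau$ a function holomorphic at $w=0$, plus a nonzero multiple of
$$\frac{\Gamma(\frac12-r)}{\Gamma(-r)}\,w^{r-1/2}.\tag{13}$$
This vanishes only for $r\in\mathbb N=\{0,1,\dots\}$. For $r\in\frac12+\mathbb N$ it is replaced by $w^{r-1/2}\log w$.

By (12), $D_2\tau$ is meromorphic at $w=0$, and it is holomorphic if $P(\alpha)\ne0$. In the latter case $\tau$ is holomorphic, and so is $\chi$. At a root, $\tau$ is a meromorphic function plus a multiple of $g^2$ if $2\nu\notin\mathbb Z$, or of $g^2\log w$ if $2\nu\in\mathbb Z$.

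Suppose $2\nu\notin\mathbb Z$, and sort powers of $Z-\alpha$ into classes modulo $\frac12\mathbb Z$. By (13), $\chi=\chi_0+\chi_1$, with $\chi_0$ in class $0$ and $\chi_1$ in class $-2\nu$. We take $\chi_1=0$ if these classes coincide.

Now $\sigma^2-4M^2g$ has nonzero parts in exactly the two classes $0$ and $-\nu$. The second can only come from $\chi_1^2$. So $\chi_1\neq0$, and the classes $0,-2\nu,-4\nu\equiv-\nu$ are distinct. This forces $\chi_0\chi_1=0$, hence $\chi_0=0$ and $\sigma=0$, contradicting $M\ne0$.

Thus $2\nu\in\mathbb Z$. Fractional powers of $w$ cannot occur in $\tau$. Nor can the terms $w^{l}\log w$, $l\ge0$, because $g^2$ has a pole. So only $r\in\mathbb N$ and $r\in-\frac12-\mathbb N$ appear.

Subtracting an element of $\mathcal S_\alpha$ for each root now makes $\chi$ holomorphic at the ends of all cuts, and hence across the cuts. The difference is entire, algebraic and decaying, so it is zero. ∎

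For a static vacuum field $\chi=0$ and $\sigma^2=4M^2g$. Lemma 4 then holds with a single level.

By Lemmas 2 and 4, $g^{-2}$ is a quadratic polynomial, and $X,X^*$ lie in the sum of the spaces $\mathcal S_\alpha$ of its roots. For a double root, $XX^*=M^2/(Z-\alpha)$ gives $X=M(Z-\alpha)^{-1/2}$ with $\alpha$ real.

For distinct roots, write $X=A+A'$ and $X^*=B+B'$, with $A,B\in\mathcal S_\alpha$ and $A',B'\in\mathcal S_{\alpha'}$. The rational part $AB+A'B'$ of $XX^*$ must vanish. Its two terms decay and have different poles, so both vanish. Up to relabelling, $X=A$ and $X^*=B'$, whence $\alpha'=\bar\alpha$. The product (11) then leaves only
$$X=M\,\frac{(Z-\bar\alpha)^m}{(Z-\alpha)^{m+1/2}},\qquad m\in\mathbb N,\tag{14}$$
for which
$$[X]=M^2(2m+\tfrac12)(\bar\alpha-\alpha)g^3 .$$
Formula (14) includes the double root. In vacuum, Sec. V A and Sec. VI are not needed.

### B. The electromagnetic null data

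**Lemma 5.** *$\dot\Omega_0/g$ and $[Q]/g$ are rational, with poles only at $\alpha,\bar\alpha$.*

*Proof.* In vacuum this follows from (3) and (14). In general, take the difference of (9) at $i=4$, insert (10) and (12), and take the residue at $Z=W$. After integration by parts, the terms containing $\tau$ combine to $-D_3(U_1\tau s^{-3})$. We obtain
$$D_3I+(n-2)P_1\dot U_2+\dot P_1U_2=\text{const}\cdot Pg^4,$$
where the right side comes from the possible logarithm and
$$I=\operatorname{Res}\big(\delta U_4s^{-4}+U_1\tau s^{-3}\big)=\delta\dot U_4+2(U_1\dot u-\dot U_1u).$$

The general solution is
$$I=-\frac{P_1U_2}{nP}+c_1g^3+c_2g^3\!\int\! g\,dW.$$
Since $I$ has no logarithm at infinity, $c_2=0$. Now $\delta\dot U_4$ is a nonzero constant times $\dot\Omega_0$, and $U_1\dot u-\dot U_1u$ is a multiple of $[X]$. The claim follows from (3) and (14). ∎

If $e=0$, then $Q=0$ by (11). Otherwise
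$$\dot Q/Q=\frac{\dot g}{2g}+\frac{[Q]}{2|e|^2g}\tag{15}$$
is rational. It remains to prove that $m=0$ and $Q=(e/M)X$. We treat two cases, writing $x=Z-\alpha$ and $w=W-\alpha$ in both.

## V. The rotating case: $\alpha\ne\bar\alpha$

### A. The electromagnetic multipoles

Assume $e\ne0$. By (3) and (15), $\ddot\zeta$ and $\dot\Omega_0$ are $g$ times rational functions. Hence $\zeta$ and $\Omega_0$ are meromorphic in $\sqrt x$ near $x=0$. By (4) and (6), so is $\dot U_3$. For $W\ne\alpha$ the same holds for $N$ and $\Lambda$, and we choose $\Lambda$ odd in $\sqrt x$.

Insert (10) into (9) at $i=3$ and integrate by parts. Modulo $Z$-derivatives of functions meromorphic in $\sqrt x$,
$$\partial_Z\big[F_3-2D_2(U_3/s)\big]\equiv-D_2\big(2\dot U_3/s+\Lambda\,\partial_ZN\big).$$
Define
$$\mathcal R(W)=\operatorname{Res}_{x=0}\big(2\dot U_3/s+\Lambda\,\partial_ZN\big).$$
Then $-D_2\mathcal R$ is the coefficient of $\log x$ in the bracket on the left. It is therefore $s^{-3}$ times a polynomial in $W$. Since it is independent of $Z$, it vanishes.

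Thus $\mathcal R$ is a multiple of $g(W)^2$. But $\mathcal R$ is odd in $\sqrt{\alpha-W}$, so $\mathcal R=0$.

By (6), $\lambda^2\mathcal R$ is a polynomial of degree at most two in $\beta$. It does not depend on $b$, because $\dot\chi$ has no poles of integer order. It vanishes for three values of $\beta$, so it vanishes identically.

Evaluate it at $\beta=2$, where $N=0$. We find that
$$\sigma C_0g-\chi\,\Omega_0,\qquad C_0=2M^2-|e|^2,$$
has no pole of integer order at $x=0$. Such poles could only come from $X(C_0g-\Omega_0^{\rm o})$, where $\Omega_0^{\rm o}$ is the part of $\Omega_0$ odd in $\sqrt x$. Hence
$$\dot\Omega_0=C_0\dot g+O(x^{m-1/2}).\tag{16}$$

So $\dot\Omega_0/g$ has at most a simple pole at $\alpha$ and, by conjugation, at $\bar\alpha$. It is $O(Z^{-2})$ at infinity. Therefore $\dot\Omega_0=Cg^3$ for a constant $C$, and (16) reads
$$C+C_0(Z-\operatorname{Re}\alpha)=O(x^{m+1}).$$
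For $m=0$ this gives $C=C_0(\bar\alpha-\alpha)/2$. For $m\ge1$ it gives $C=C_0=0$. In both cases $\dot\Omega_0=C_0[X]/M^2$.

By (3), $[Q]=|e|^2[X]/M^2$, and (15) yields
$$Q=(e/M)X.$$

### B. The gravitational multipoles

Work on any one of the levels. Near $x=0$, all coefficients of $\Xi$, $U$ and $F_i$ are polynomials in $\log x$ with coefficients meromorphic in $\sqrt x$, because this class is closed under quadrature.

Assign weight $1$ to $x$ and $w$, weight $0$ to $\log x$, and weight $m+\frac12$ to $\varepsilon$. Then $k$ has weight $-(m+1)$. The weight of a sum is the least weight of its terms.

The term $\varepsilon Y$ has weight $0$, and $\varepsilon Y^*$ has positive weight. By (3), $\zeta$ and $\Omega_0$ are $O(x^{-1/2})$, so $\varepsilon^2\zeta$ and $\varepsilon^2\Omega_0$ have positive weight. Induction in (4) shows that all further terms of $\Xi$ and $\Xi^*$, including the integration constants, have positive weight.

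Modulo positive weights, (2) then gives
$$\gamma=\gamma_0,\qquad f^{-1}=1+\varepsilon X,\qquad \varepsilon^2\Omega=\varepsilon X .$$
Hence, again modulo positive weights,
$$U=1+c\,x^{-m-1/2}\varepsilon,\qquad c\ne0.$$

Let $\varpi$ be the least weight among the terms $F_ik^{n-i}$ with $i\le n$. Since $P$ vanishes to order $n/2$ at $\alpha$,
$$\varpi\le-n(m+\tfrac12).$$
Let $F_*$ collect the terms of weight $\varpi$ that carry the highest power of $\log x$, with that power removed. The term in $K$ has higher weight. So (9) gives
$$\partial_ZF_*+(\partial_ZN_*)\,\partial_kF_*=0,\qquad N_*=\tfrac c2\int x^{-m-1/2}s^{-3}dx .$$
By homogeneity,
$$F_*=w^{\varpi}\,\Pi\big(w^{m+1}(k-N_*)\big),$$
where $\Pi\ne0$ is a polynomial of degree at most $n$.

For $x\neq0$, $F_*$ is regular at $w=0$ on both sheets of $s$. On these sheets (13) gives $N_*=\pm c'w^{-m-1}$ plus a holomorphic function, with $c'\ne0$. Hence $\Pi$ vanishes at both $c'$ and $-c'$ to order at least $-\varpi/(m+1)$. Counting zeros,
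$$n\ge n\,\frac{2m+1}{m+1},$$
and so $m=0$.

## VI. The non-rotating case: $\alpha=\bar\alpha$

Here $X=X^*=Mx^{-1/2}$. By Lemma 5 and (15),
$$Q=e\,x^{-1/2}\mathrm e^{i\psi},$$
where $\psi$ is a real polynomial in $1/x$ without constant term. For example, $\psi\propto1/x$ adds a magnetic dipole to Reissner–Nordström.

Suppose that $e\ne0$ and that $\psi$ has degree $\kappa\ge1$. Put $d=2\kappa+1$. By (3),
$$\zeta\sim c\,x^{-d},\qquad \Omega_0\sim c_1x^{-\kappa-1},\qquad c,c_1\ne0 .$$
We derive a contradiction.

### A. The potential near $x=0$

As $x\to0^+$, all coefficients have asymptotic expansions in the terms $x^{j/2}(\log x)^l\mathrm e^{ir\psi}$. Assign weight $1$ to $x$ and $w$, weight $d/2$ to $\varepsilon$, and weight $0$ to logarithms and phases. Then $k$ has weight $-(\kappa+1)$.

Quadrature in $Z$ raises the weight of an oscillating term by $\kappa+1$, and that of any other term by $1$. Differentiation does the reverse. The terms $\varepsilon Y$ and $\varepsilon^2\Omega_0$ have weight $\kappa$, while $y=c\,\varepsilon^2x^{-d}$ has weight $0$.

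By induction in (4), $\Xi$ has weight $\kappa$. Indeed, the primitive of $\mathcal N$ and the integration constants have weight at least $2\kappa$. So does the primitive of $\dot\zeta\varepsilon^2\vartheta q$, since below weight $2\kappa$ every term of $q$ oscillates.

Modulo weight $2\kappa$, we therefore have $q=Q(\eta-\zeta)^{-1/2}$ and $\xi=\xi^*$. From (4), the leading part of $\xi$ is
$$\xi_1=M\varepsilon x^{-1/2}\sum_j e_jy^j,\qquad e_0=1,\qquad \frac{e_j}{e_{j-1}}=\Big(1-\frac1{2j}\Big)\Big(1-\frac d{2dj+1}\Big).$$
In particular $e_j=O(1/j)$.

By (2), both $\gamma-\gamma_0$ and $\varepsilon^2(\Omega-\Omega_0)$ have weight at least $2\kappa$. The part of $U$ odd in $\varepsilon$ thus starts at weight $\kappa$ with
$$V_1=2(2-\beta)\xi_1/\lambda .$$
The even part of $U-1$ starts at weight $2\kappa$ with a term $V_2$, and $\lambda V_2$ is affine in $\beta$. Neither $V_1$ nor $V_2$ oscillates or depends on $b$.

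At $\beta=2$, Eq. (5) gives
$$V_2=2\gamma_2-4\xi_1^2+\frac{c_1^2}{c}\,\frac{\varepsilon^2}{x}\,\frac y{(1-y)^2},$$
where $\gamma_2$ is the leading part of the $\eta$-primitive of $(\eta-\zeta)(\xi_\eta^2-q_\eta q^*_\eta)$. As a series in $y$, this integrand has coefficients $O(j)$, and integration divides them by $j+1$. The coefficients of $\xi_1^2$ are bounded too. Hence
$$V_2\big|_{\beta=2}=\frac{\varepsilon^2}x\sum_ju_jy^j,\qquad u_j=\frac{c_1^2}{c}\,j+O(1).\tag{17}$$

### B. The averaged Hamiltonian

Fix one of the three energies. The operator $\{H,\cdot\}$ raises weights by at least $\kappa-1$. So if the weight of $F_ik^{n-i}$ does not exceed that of any earlier term, its leading part is independent of $Z$. That part is then a monomial $w^jk^{n-i}$ with $j\ge0$.

The term $w^nk^n$ has weight $-n\kappa<0$. Consequently $F'$ has a least weight $\varpi\le-n\kappa$, and its leading part $F_*$ is a polynomial in $w$ and $k$. If $K\ne0$ then $n\geq4$, so the last term of (8) lies above all weights used below.

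Put $H_1=kV_1$, $H_2=kV_2$ and $T=\int H_1dZ$. By (8), the terms of $F'$ with odd $i$ start at weight $\varpi+\kappa$ with $\{T,F_*\}$. The even part of (8) at weight $\varpi+2\kappa-1$ then shows that
$$\{H_2,F_*\}+\{H_1,\{T,F_*\}\}$$
has no residue at $Z=W$. By the Jacobi identity, the second term equals $\frac12\{\{H_1,T\},F_*\}$ plus a $Z$-derivative. Thus
$$\{\bar H,F_*\}=0,\qquad \bar H=\operatorname{Res}_{Z=W}\big(H_2+\tfrac12\{H_1,T\}\big).$$

By homogeneity, $kw\bar H$ is a power series in $v=-c\,k^{-2}w^{-d-1}$. Its constant term is $xU_2\ne0$. Likewise $F_*=k^{n'}w^{j'}\Pi(v)$, where $n'>0$ and $\Pi$ is a polynomial with $\Pi(0)\ne0$.

The leading order of the bracket gives $j'=n'$. Since $F_*$ is polynomial in $w$, this forces
$$\deg\Pi\le \frac{n'}{d+1}\le \frac{n'}4 .$$
The series $F_*\bar H^{n'}$ depends only on $v$ and commutes with $\bar H$, so it is constant. Therefore
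$$kw\bar H=\text{const}\cdot\Pi(v)^{-1/n'}.\tag{18}$$
This function is $O(|v-v_i|^{-1/4})$ at each of its finitely many singular points $v_i$.

### C. The contradiction

The series $\lambda^2\bar H$ is a polynomial of degree at most two in $\beta$. By interpolation, $kw\bar H$ at $\beta=2$ is a linear combination of the three functions (18). Its square mean on the circles $|v|=\text{const}$ is therefore bounded throughout its disc of convergence, whenever that disc is finite.

At $\beta=2$, however, $H_1=0$, and (17) gives
$$kw\bar H=\sum_ju_j\binom{(d+1)j}{j}v^j .$$
By Stirling's formula, the coefficients are asymptotic to a nonzero constant times $j^{1/2}v_0^{-j}$, for some $v_0>0$. By Parseval's identity, the square means diverge as $|v|\to v_0$.

This contradiction shows that $\psi=0$. Hence $Q=(e/M)X$ in this case too.

## VII. The Kerr–Newman metric

After a translation of $z$ we have $\alpha=ia$, and Secs. V and VI give
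$$Y=(M,e)\,(Z-ia)^{-1/2}.$$
Put $\Sigma^2=M^2-a^2-|e|^2$. The first equation of (3), with $\zeta=Z+O(1/Z)$, is solved in terms of a parameter $\upsilon$ by
$$Z=\upsilon-\frac{a^2}{4\upsilon},\qquad \zeta=\upsilon+\frac{\Sigma^2}{4\upsilon}.$$

The Kerr–Newman potentials are
$$\Xi=(M,e)\left[\frac{R_++R_-}2-ia\,\frac{R_+-R_-}{2\Sigma}\right]^{-1},\qquad R_\pm^2=(\zeta\pm\Sigma)(\eta\pm\Sigma),$$
where $\Sigma$ may be imaginary and $\Sigma=0$ is understood as a limit. As $\eta\to\infty$, we have $\varepsilon R_\pm\to\sqrt\upsilon\pm\Sigma/(2\sqrt\upsilon)$. So $\varepsilon$ times the bracket tends to
$$\sqrt\upsilon-\frac{ia}{2\sqrt\upsilon}=(Z-ia)^{1/2}.$$

The two fields have the same null data as functions of $\zeta$. By Sec. II B they coincide near infinity. In the static vacuum case $X=X^*$ forces $a=0$. This proves Theorems 1 and 2. ∎

*Proof of the Corollary.* Use the mass shell to eliminate the product $p_Zp_\eta$ from the conserved quantity of the Killing tensor. What remains is a sum of powers of $p_Z$ and of $p_\eta$, with coefficients polynomial in $E$, $L$ and $\mu^2$.

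If only the zeroth power occurs, conservation makes its coefficient independent of position. The tensor is then generated by the metric, $\partial_t$ and $\partial_\phi$. Otherwise generic levels are integrable, and Theorem 2 applies. The converse is Carter's theorem [2]. ∎

The Corollary also covers charged particles. Take a polynomial integral of the Lorentz force that commutes with $E$ and $L$ and is not a polynomial in $E$, $L$ and the Hamiltonian. Its highest-degree part is an invariant Killing tensor. If that tensor is generated by the metric, $\partial_t$ and $\partial_\phi$, subtract the corresponding polynomial and repeat. The process ends with a tensor to which the Corollary applies.

## VIII. Conclusions

Among isolated Einstein–Maxwell fields of nonzero mass, a polynomial constant of Carter's type exists only for Kerr–Newman. Its existence on four levels already fixes every gravitational and electromagnetic multipole, including the gyromagnetic ratio. In vacuum, light rays with two impact parameters suffice.

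The general Killing tensor of [3] therefore cannot exist. No invariant hidden symmetry of any rank exists for Curzon's metric, for the non-spherical Zipoy–Voorhees metrics, for the Tomimatsu–Sato metrics other than Kerr, or for a two-centre Majumdar–Papapetrou field.

For isolated fields of nonzero mass and polynomial integrals, this proves the conjecture stated in [5] and extends it to Einstein–Maxwell theory. The argument does not cover zero mass, a cosmological constant, or integrals that are not polynomial in the momenta. We also do not know whether the numbers two and four are optimal.

## References

1. GRAVITY Collaboration, Astron. Astrophys. **636**, L5 (2020); Event Horizon Telescope Collaboration, Astrophys. J. Lett. **875**, L1 (2019).
2. B. Carter, Phys. Rev. **174**, 1559 (1968); M. Walker and R. Penrose, Commun. Math. Phys. **18**, 265 (1970).
3. J. Ospino, J. L. Hernández-Pastora and L. A. Núñez, *All analytic solutions for geodesic motion in axially symmetric space-times*, arXiv preprint (2022).
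4. J. Brink, arXiv:0911.1589 and arXiv:0911.1595.
5. C. Markakis, arXiv:1202.5228.
6. C. M. Will, arXiv:0812.0110; S. Mirshekari and C. M. Will, arXiv:1009.2839.
7. B. S. Kruglikov and V. S. Matveev, arXiv:1111.4690.
8. A. Vollmer, arXiv:1506.06926 and arXiv:1602.08968.
9. A. J. Maciejewski, M. Przybylska and T. Stachowiak, arXiv:1302.4234.
10. D. Kokkinos, *Killing tensors of Weyl's class*, arXiv:2608.22523.
11. K. Rosquist and G. Pucacco, arXiv:0804.2765.
12. H. Friedrich, arXiv:gr-qc/0606133; A. E. Aceña, arXiv:0810.4256.
13. G. D. Birkhoff, *Dynamical Systems* (AMS, 1927); V. N. Kolokol'tsov, Math. USSR Izv. **21**, 291 (1983).
14. S. L. Ziglin, Funct. Anal. Appl. **16**, 181 (1982).
15. F. J. Ernst, Phys. Rev. **168**, 1415 (1968).
16. T. P. Sotiriou and T. A. Apostolatos, arXiv:gr-qc/0407064; G. Fodor, E. dos Santos Costa Filho and B. Hartmann, arXiv:2012.05548.
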